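\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=2.6cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\pr}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\veps}{\varepsilon}
\newcommand{\Ot}{\widetilde O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\sL}{\mathsf L}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}

\title{Ordered random walks and the Airy line ensemble:\\ the optimal exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study $d=\lfloor T^a\rfloor$ independent continuous-time random walks which are conditioned to stay ordered and are observed near time $T$. Denisov, FitzGerald and Wachtel showed that for $a<3/50$ and log-concave increments the top walks converge, under the Brownian edge scaling, to the Airy line ensemble. We prove this convergence for all $a<3/7$, and we show by an example that it can fail for every $a\in[3/7,1)$. Log-concavity is not needed: we assume that the increments have an exponential moment and either have an absolutely continuous component or lie on a lattice. The proof rests on upper and lower bounds for the harmonic function that hold in the whole Weyl chamber for all large $d$.
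\end{abstract}

\paragraph{2020 MSC classes.} Primary 60G50, 60K35; secondary 60B20, 60F17.

\section{Introduction}

The Airy line ensemble was found by Pr\"ahofer and Spohn~\cite{PS} in a growth model, and Corwin and Hammond~\cite{CH} constructed it as a family of continuous non-intersecting curves. It is expected to appear at the edge of any large system of diffusing paths that are forced to keep their order. A basic example of such a system is a collection of independent random walks conditioned to stay ordered. For general increments this process was constructed by Eichelsbacher and K\"onig~\cite{EK} and by Denisov and Wachtel~\cite{DW} as a Doob transform. Since a walk can jump over its neighbour, the Karlin--McGregor formula does not apply and the harmonic function is not explicit.

For integrable walks, convergence to the Airy line ensemble was proved in~\cite{DNV}. General criteria for convergence are given in~\cite{AH,HZ}, and the second of these was recently applied in~\cite{HXX} to Markov chains that satisfy dynamical loop equations, such as non-intersecting Bernoulli walks. That application uses the explicit form of the transition probabilities.

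The closest results concern a number $d$ of walks that is small compared with the time $T$. Baik and Suidan~\cite{BS2} obtained the Tracy--Widom law for non-intersecting bridges when $d$ is smaller than a power of $\log T$. Denisov, FitzGerald and Wachtel~\cite{DFW} proved functional convergence to the Airy line ensemble for $d=\lfloor T^a\rfloor$ with $a<3/50$, for increments with a log-concave density or satisfying a related likelihood ratio condition. They point out that this exponent is not optimal, and we know of no later improvement. For last passage percolation in thin rectangles the analogous result holds for $a<3/7$~\cite{BS1,BM}. There the passage time is a Lipschitz function of the walks, so a strong coupling with Brownian motion applies directly. Conditioning on an event of very small probability has no such stability.

In this paper we prove convergence for all $a<3/7$ and show that this exponent cannot be increased. Heuristically, overshoots make the walks behave like Brownian particles that may overlap by a fixed length $\ell$. This moves the edge by an amount of order $d$, whereas the edge fluctuates on the scale $T^{1/2}d^{-1/6}$. The two scales meet at $d=T^{3/7}$.

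As in~\cite{DFW}, we construct a superharmonic function by modifying the Vandermonde determinant. Our function contains the exact harmonic function of two walks, in the manner of the trial states used for dilute one-dimensional gases~\cite{ARS}. We also construct a matching subharmonic function. The two are close enough to bound the relative entropy of the ordered random walk with respect to an explicit Markov process. We then compare this process with Hermitian Brownian motion through the backward equation, without any coupling.

Section~\ref{sec:results} contains the results. The superharmonic function is constructed in Section~\ref{sec:super} and the subharmonic function in Section~\ref{sec:lower}. Convergence is proved in Section~\ref{sec:conv} and optimality in Section~\ref{sec:opt}. Two lemmas on one-dimensional walks are proved in the Appendix.

\section{Statement of results}\label{sec:results}

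\subsection{Background and notation for ordered random walks}

Let $S=(S_1,\dots,S_d)$ consist of independent compound Poisson processes. Each jumps at rate one, and the jumps are copies of a random variable $X$ with law $\mu$. Put
\[
W^d=\{x:x_1<\dots<x_d\},\qquad \tau=\inf\{t:S(t)\notin W^d\},\qquad \Delta(x)=\prod_{i<j}(x_j-x_i).
\]
Following~\cite{DFW}, let
\begin{equation}\label{Vdef}
V(x)=V_d(x)=\lim_{t\to\infty}\E_x[\Delta(S(t));\tau>t],\qquad x\in W^d .
\end{equation}
For large $d$, the existence and positivity of this limit also follow from Sections~\ref{sec:super} and~\ref{sec:lower}. Like $\Delta$ and $\tau$, the function $V$ depends only on the gaps $x_{i+1}-x_i$ and is non-decreasing in each of them. With $V=0$ outside $W^d$, it is harmonic: $\sum_i\int V(x+ze_i)\mu(dz)=dV(x)$. The \emph{ordered random walk} is the Doob transform of the killed process by $V$, and $\pr^{(V)}_x$ denotes its law. Under this law $S_i$ jumps by $z$ at rate $\nu_i^V(z)\mu(dz)$, where $\nu_i^V(z)=V(x+ze_i)/V(x)$. The total jump rate is $d$.

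\subsection{Class of random walks considered}\label{sec:class}

We assume that $\E X=0$, $\E X^2=1$ and that
\begin{enumerate}[(i)]
\item $\E e^{\delta_0|X|}<\infty$ for some $\delta_0>0$;
\item either $\mu$ has a non-zero absolutely continuous component, or the support of $\mu$ generates a lattice $\lambda\mathbb Z$.
\end{enumerate}
In particular, every density with an exponential moment is allowed.

\subsection{Convergence of ordered random walks to the Airy line ensemble}

Let $d=\lfloor T^a\rfloor$. We use the same scaling as~\cite{DFW},
\[
X_i^T(t)=T^{a/6-1/2}\Big(S_{d-i+1}(T+2T^{1-a/3}t)-2T^{1/2+a/2}-2T^{1/2+a/6}t\Big).
\]
Let $\mathcal L=(\mathcal L_1>\mathcal L_2>\dots)$ be the parabolic Airy line ensemble. If $S$ is replaced by $d$ non-intersecting Brownian motions started from zero, then $(X_i^T)_{i\le k}$ converges weakly to $(\mathcal L_i)_{i\le k}$, uniformly on compact sets; see~\cite{CH} and \cite[Theorem~2.1]{DOV}.

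\begin{theorem}\label{thm:main}
Suppose that the conditions of Section~\ref{sec:class} hold, that $0<a<3/7$, and that the starting points $x\in W^d$ satisfy $\max_j|x_j|=o(T^{1/2-a/6})$. Then for all $k\ge1$ and $L>0$, under $\pr_x^{(V)}$, the process $(X_1^T,\dots,X_k^T)$ converges weakly to $(\mathcal L_1,\dots,\mathcal L_k)$ as $T\to\infty$, in the uniform metric on $[-L,L]$. In particular, $X_1^T(0)$ converges to the Tracy--Widom GUE distribution.
\end{theorem}

The main ingredient is a two-sided estimate of $V$ (Propositions~\ref{prop:super} and~\ref{prop:sub}). It has the following simple consequence, in which $\ell\ge0$ is the constant of Lemma~\ref{lem:two}.

\begin{proposition}\label{prop:V}
For every $\veps>0$, all large $d$ and all $x\in W^d$, with $x\in(\lambda\mathbb Z)^d$ in the lattice case,
\[
\Big|\log\frac{V(x)}{\Delta(x_1+\ell,x_2+2\ell,\dots,x_d+d\ell)}\Big|\le d^{\veps}\,\Omega(x),\qquad \Omega(x):=d\sum_{i=1}^{d-1}(1+x_{i+1}-x_i)^{-2}.
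\]
\end{proposition}

\subsection{Optimality of the exponent}

\begin{theorem}\label{thm:opt}
Let $\pr(X=\pm1)=1/2$, $x_j=j/d$ and $3/7\le a<1$. Then under $\pr_x^{(V)}$ the variable $X_1^T(0)$ does not converge to the Tracy--Widom GUE distribution. If $a>3/7$, then $X^T_1(0)\to-\infty$ in probability.
\end{theorem}

This example satisfies every hypothesis of Theorem~\ref{thm:main} except the bound on $a$. Being bounded, it also satisfies Condition (ii)$'$ of~\cite{DFW}.

\begin{remark}
Theorem~\ref{thm:opt} shows that $3/7$ is optimal for the class of Section~\ref{sec:class}; we do not prove this for each individual law. We also do not decide whether convergence holds for $a\ge3/7$ with a different centring. Singular non-lattice laws, some of which satisfy Condition (ii)$'$ of~\cite{DFW}, are not covered, because we need an exponential rate in the renewal theorem.
\end{remark}

\section{Superharmonic functions}\label{sec:super}

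\subsection{Preliminaries and notation}

\begin{lemma}\label{lem:fixed}
Fix $d$ and put $N=d(d-1)/2$. If $|\phi(x)-\Delta(x)|\le C(1+|x|)^{N-1/2}$ on $W^d$, then $\E_x[\phi(S(t))-\Delta(S(t));\tau>t]\to0$ as $t\to\infty$.
\end{lemma}

\begin{proof}
Theorem~1 of~\cite{DW}, applied to $S$ at integer times, gives $\pr_x(\tau>t)\le C(x)t^{-N/2}$. By H\"older's inequality the expectation is $O(t^{-1/4+N/(2n)})$ for every $n>1$.
\end{proof}

In the lattice case, rounding all gaps of $x$ up to multiples of $\lambda$ does not change $\tau$. By Lemma~\ref{lem:fixed} it does not change $V$ either. It therefore shifts the ordered random walk by a deterministic vector with entries $O(d)$, which is negligible in Theorem~\ref{thm:main}. So in the lattice case we assume that all positions lie in $\lambda\mathbb Z$.

The next lemma, proved in the Appendix, describes the gap between two walks.

\begin{lemma}\label{lem:two}
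There are constants $\ell\ge0$, $\ell'\in\mathbb R$, a function $w$, and a non-decreasing function $v$ vanishing on $(-\infty,0]$, such that the following hold for $u>0$. We write
\[
\sL_2\phi(u)=\sum_{\pm}\E\Big[\frac{v(u\pm X)}{v(u)}\big(\phi(u\pm X)-\phi(u)\big)\Big],\qquad g(u)=\E\big[X(v(u+X)+v(u-X))\big].
\]
\begin{enumerate}[(i)]
\item $\E[v(u+X)+v(u-X)]=2v(u)$, $|v(u)-u-\ell|\le Ce^{-cu}$, and $v(u)\asymp u+\ell\asymp1+u$.
\item For some $z_0>0$ with $\pr(X\ge z_0)>0$ we have $v(u)-v(u-z_0)\ge c$.
\item $\sL_2w=-g/v$ and $|w(u)-\ell'/(u+\ell)|\le Ce^{-cu}$.
\item $\sL_2v^{-\vartheta}\le-c_\vartheta v^{-2-\vartheta}$ for $\vartheta\in(0,1)$.
\end{enumerate}
\end{lemma}

From now on $d$ is large. Fix $\kappa\in(0,1/10)$ and put
\[
R=d^\kappa,\qquad M=R^{1.04},\qquad p=3-\kappa,\qquad \alpha=1-\kappa .
\]
Constants may depend on $\mu$, $a$ and $\kappa$, but \emph{the exponent in $R^C$ never depends on $\kappa$}. We write $f\lesssim g$ or $f=\Ot(g)$ if $|f|\le C(\log d)^Cg$. If $f$ depends on a jump size $z$, this bound may contain a factor $e^{c|z|}$, where $c$ is a small fraction of $\delta_0$. Such estimates can be multiplied and integrated against $\mu$. Terms that refer to non-existent walkers are zero.

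For $x\in W^d$ put
\begin{gather*}
u_i=x_{i+1}-x_i,\qquad v_i=v(u_i),\qquad \gamma_i=\frac1{u_i+\ell},\qquad \xi_i=x_i+\ell i,\qquad y_i=x_i+Ri,\\
\bar u_{ij}=\frac{x_j-x_i}{j-i},\qquad \rho_{ij}=\frac1{\bar u_{ij}+R},\qquad K_{ij}=\frac1{1+|i-j|}.
\end{gather*}
A \emph{window} is an interval of indices $[i,j]$ with $j-i\ge2$. It is \emph{dense} if $\bar u_{ij}\le2M$. An index $i$ is \emph{jammed} if $u_{i-1}+u_i\le c_0R$, where $c_0$ is a small constant. Define
\[
r_i^2=\sum_jK_{ij}\rho_{j,j+2}^2,\qquad q_i=R^{1/4}r_i+\sum_{|j-i|\le1}\frac1{v_j},\qquad J_i=\frac{1\{i\text{ is jammed}\}}{v_{i-1}v_i}.
\]
Thus $r_i$ is a local density which ignores isolated close pairs, while $q_i$ sees them. All errors will be measured by
\[
\cG=\sum_ir_i^2q_i^p,\qquad \cJ=\sum_iJ_i,\qquad \cF=\sum_i\psi(1/\rho_{i,i+2}),\qquad\text{where }\psi(s)=\frac{M^p}{s^2(s+M)^p}.
\]
We use the following elementary facts throughout.
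\begin{enumerate}[(F1)]
\item $\rho_{ij}\le Cr_l$ for every $l$ in a window $[i,j]$. Also $r_i\asymp r_{i+1}$, $r_i\lesssim 1/R$, $r_i\le R^{-1/4}q_i$ and $q_i\le C$.
\item $\sum_jK_{ij}r_j^2\lesssim r_i^2$. Hence $\sum_{i,j}K_{ij}r_j^2q_i^bq_j^{b'}\lesssim\cG$ if $b,b'\ge0$ and $b+b'\ge p$.
\item If $i$ is not jammed, then $\min(1/v_{i-1},1/v_i)\le Cr_i$. Hence $1/(v_{i-1}v_i)\le J_i+Cr_iq_i$. Also $J_i\le R^Cr_i^2q_i^3$.
\item $\sum_{j-i\ge2}\psi(1/\rho_{ij})/(j-i)\lesssim\cF$ and $\sum_ir_i^2\min(1,Mr_i)^p\lesssim\cF\le R^C\cG$.
\item A jump of size $z$ within $W^d$ changes each of $\rho_{ij}$, $r_i$, $v_i$ by a factor of at most $C(1+|z|)$.
\end{enumerate}
The first bounds in (F1) and (F4) follow from Jensen's inequality, since the mean of $1/\rho_{l,l+2}$ over $i\le l\le j-2$ is at most $2/\rho_{ij}$. The second bound in (F4) is also Jensen's inequality, and (F2) follows from $\sum_jK_{ij}K_{jl}\lesssim K_{il}$. Fact (F5) controls all Taylor remainders.

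\subsection{An approximately harmonic function}

Let $\zeta$ be a smooth non-increasing function that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $\omega(u)=u+\ell+(R-\ell)\zeta(u/M)$. Define $\hat\omega$ by $\hat\omega'/\hat\omega=1/\omega$ and $\hat\omega(u)=u+\ell$ for $u\ge2M$. Then $\hat\omega\asymp\omega\asymp u+R$ and $|\omega'-1|\le CR/M$. Define
\[
h(x)=\prod_iv(u_i)\prod_{j-i\ge2}(j-i)\,\hat\omega(\bar u_{ij}),\qquad x\in W^d,
\]
and let $h_0$ be the same product with $u_i+\ell$ in place of $v(u_i)$. If there is no dense window, then $h_0(x)=\Delta(\xi)$. For a positive function $\phi$ on $W^d$, extended by zero, and for any function $G$, put
\begin{gather*}
\cH\phi=\sum_i\int\Big(\frac{\phi(x+ze_i)}{\phi(x)}-1\Big)\mu(dz),\qquad \nu_i(z)=\frac{h(x+ze_i)}{h(x)},\\
\delta_iG=G(x+ze_i)-G(x),\qquad \sL G=\sum_i\int\nu_i\,\delta_iG\,d\mu .
\end{gather*}
Thus $\phi$ is superharmonic for the killed process if $\cH\phi\le0$, and
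\begin{equation}\label{tilt}
\cH(he^G)=\cH h+\sum_i\int\nu_i(e^{\delta_iG}-1)\,d\mu .
\end{equation}

Let $\eta_i(z)=v(u_i+z)/v_i-1-z\gamma_i$, so that $\eta_i=\Ot(e^{-cu_i})$. For all $z$,
\begin{equation}\label{factor}
\nu_i=(1+A_i)(1+A_i')B_i+\Ot(r_i^5),\qquad A_i=z\gamma_{i-1}+\eta_{i-1}(z),\quad A_i'=-z\gamma_i+\eta_i(-z).
\end{equation}
Here $B_i=1+\sum_{n=1}^4B_{i,n}z^n$ is the Taylor polynomial of the factor that comes from the windows with endpoint $i$, and $B_{i,n}=\Ot(r_i^n)$. For jumps out of $W^d$, both $\nu_i$ and $(1+A_i)(1+A_i')$ vanish.

Let $b_i^y=\sum_{j\ne i}(y_i-y_j)^{-1}$, and let $\sL^y=\sum_i(\frac12\partial_i^2+b_i^y\partial_i)$ be the generator of Dyson Brownian motion in the variables $y$. Put $b_i^h=\partial_i\log h_0$ and $w_0(u)=\ell'/(u+R)$.

\begin{lemma}\label{lem:gen}
\begin{enumerate}[(i)]
\item $\int z\nu_i\,d\mu=b_i^h+\Ot(r_iq_i+q_i^3+J_i)=b_i^y+\Ot(Rq_i^2)$ and $\int z^2\nu_i\,d\mu=1+\Ot(q_i)$.
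\item $\sL v_i^{-\vartheta}\le-c_\vartheta v_i^{-2-\vartheta}+\Ot(r_iq_i^{1+\vartheta}+J_i+J_{i+1})$ for $\vartheta\in(0,1)$.
\item $\sL w(u_i)=-g(u_i)/v_i+\sL^yw_0(u_i)+\Ot(Rr_iq_i^3+J_i+J_{i+1})$, and $\sL^yw_0(u_i)=\Ot(r_i^2q_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) follows from \eqref{factor} and (F3). Only walkers $i$ and $i+1$ change $u_i$, and by symmetry we discuss $i+1$. Write $\nu_{i+1}=(1+A_{i+1})\varrho$. Replacing $\varrho$ by $1$, for both walkers, gives $\sL_2$. Since $\varrho-1=\Ot(r_i+1/v_{i+1})$ and $\delta_{i+1}v_i^{-\vartheta}=\Ot(v_i^{-1-\vartheta})$, part (ii) follows from Lemma~\ref{lem:two}(iv) and (F3).

Let $\tilde b_i,\tilde b_{i+1}$ be $b^y_i,b^y_{i+1}$ without their mutual term. As $w_0''+2w_0'/(u+R)=0$,
\[
\sL^yw_0(u_i)=w_0'(u_i)(\tilde b_{i+1}-\tilde b_i)=\frac{\ell'}{u_i+R}\sum_{l\ne i,i+1}\frac1{(y_l-y_i)(y_l-y_{i+1})}=\Ot(r_i^2q_i).
\]
It remains to compare $\int(\varrho-1)(1+A_{i+1})\delta_{i+1}w(u_i)\,d\mu$ with $w_0'(u_i)\tilde b_{i+1}$. Each is $\Ot(v_i^{-2}(r_i+1/v_{i+1}))$, which is enough if $i+1$ is jammed. Otherwise we use
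\begin{equation}\label{dw}
\varrho-1=z\tilde b_{i+1}+\Ot\big(R(r_i+1/v_{i+1})^2\big),\qquad (1+A_{i+1})\delta_{i+1}w(u_i)=zw_0'(u_i)+\Ot(Rv_i^{-3}).
\end{equation}
The difference is then $\Ot(Rq_i^2v_i^{-1}(r_i+1/v_{i+1}))$, which is $\Ot(Rr_iq_i^3)$ by (F3).
\end{proof}

If $X$ is not symmetric, a colliding pair has a net drift $g/v$. We compensate for it by
\[
\chi=\ell'\sum_{j-i\ge2}\beta_{ij}\rho_{ij}+\sum_i\beta_iw(u_i),\qquad \beta_{ij}=\sum_{l<i}\frac1{y_j-y_l}-\sum_{l>j}\frac1{y_l-y_i},\qquad \beta_i=\beta_{i,i+1}.
\]

\begin{lemma}\label{lem:approx}
We have $-R^C\cG\le\cH h+\sL\chi\le-c\cJ+\Ot(R^{-0.04}\cF+R^{1.83}\cG)$.
\end{lemma}

\begin{proof}
\emph{Step 1.} Put $N_i=(1+A_i)(1+A_i')$ and $N_i^0=(1+z\gamma_{i-1})(1-z\gamma_i)$. Then
\[
\sum_i\int(N_i^0B_i-1)\,d\mu=\sum_{n=2}^4\frac{\E X^n}{n!}\sum_i\frac{\partial_i^nh_0}{h_0}+\Ot(\cG).
\]
Let $n\in\{3,4\}$. Expand $\partial_i^nh_0/h_0$ by the product rule, and group the terms by the set $I$ of indices occurring in the differentiated factors. Suppose that no dense window has both endpoints in $I$. Then these factors are those of $\Delta(\xi)$. The terms with $|I|\le n$ vanish, and those with $|I|=n+1$ cancel because $\sum_{i\in I}\prod_{j\in I\setminus\{i\}}(\xi_i-\xi_j)^{-1}=0$. In every other term some $j\in I\setminus\{i\}$ has $Mr_j\ge c$, and at most two derivatives fall on nearest-neighbour factors. The sum of these terms is
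\[
\lesssim\sum_{i,j}K_{ij}(Mr_j)^2r_iq_i^2\lesssim M^2\sum_ir_i^3q_i^2\lesssim R^{1.83}\cG .
\]

For $n=2$, put $\zeta_{ij}=\zeta(\bar u_{ij}/M)$ for windows, $\zeta_{i,i+1}=0$, and $\omega_{ij}=\bar u_{ij}+\ell+(R-\ell)\zeta_{ij}$. With $m=j-i$ and $m'=l-j$, a direct calculation gives
\[
\frac12\sum_i\frac{\partial_i^2h_0}{h_0}=\sum_{j-i\ge2}\frac{1-\omega'(\bar u_{ij})}{m^2\omega_{ij}^2}+\sum_{i<j<l}T_{ijl},\qquad
T_{ijl}=(R-\ell)\frac{m(\zeta_{ij}-\zeta_{il})+m'(\zeta_{jl}-\zeta_{il})}{mm'(m+m')\omega_{ij}\omega_{jl}\omega_{il}} .
\]
Only dense windows contribute, and for these $\rho_{ij}^2\le C\psi(1/\rho_{ij})$. So the first sum is $\Ot(R\cF/M)$. To bound $T_{ijl}$ from above, assume by symmetry that $\bar u_{ij}\le\bar u_{il}\le\bar u_{jl}$. Then $\zeta_{jl}\le\zeta_{il}$, so $T_{ijl}\le0$ unless $[i,j]$ is a dense window. In that case $\zeta_{ij}-\zeta_{il}\le C(\bar u_{il}-\bar u_{ij})/M\le Cm'\omega_{jl}/((m+m')M)$, and
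\[
T_{ijl}\le C\frac RM\,\frac{\psi(1/\rho_{ij})}{(m+m')^2}.
\]
By (F4), the positive parts of the $T_{ijl}$ sum to $\Ot(R^{-0.04}\cF)$. Also $|T_{ijl}|\le R^CK_{ij}K_{jl}r_j^3q_j^2$, since $T_{ijl}\neq0$ implies $Mr_j\ge c$. Hence $\sum|T_{ijl}|\le R^C\cG$.

\emph{Step 2.} We now add $\sum_i\int(N_i-N_i^0)B_i\,d\mu$. If $i$ is jammed, we write
\[
N_i-N_i^0=\eta_{i-1}(z)+\eta_i(-z)+A_iA_i'+z^2\gamma_{i-1}\gamma_i .
\]
The last two terms, together with the non-positive term $T_{i-1,i,i+1}$, contribute
\[
\int A_iA_i'\,d\mu+\frac{\gamma_{i-1}+\gamma_i}{u_{i-1}+u_i+2R}+\Ot(r_iJ_i).
\]
Since $v$ is monotone, $A_iA_i'\le0$. By Lemma~\ref{lem:two}(ii) the integral is at most $-cJ_i$. The fraction is at most $Cc_0J_i$. So for small $c_0$ the contribution lies between $-CJ_i$ and $-cJ_i$. If $i$ is not jammed, then
\[
N_i-N_i^0=\eta_{i-1}(z)(1-z\gamma_i)+\eta_i(-z)(1+z\gamma_{i-1})+\Ot(r_i^5).
\]

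Let $\epsilon_i$ be the indicator that $i$ is not jammed. We claim that both $B_{i+1,1}-\epsilon_{i+1}\gamma_{i+1}$ and $B_{i,1}+\epsilon_i\gamma_{i-1}$ equal $\beta_i+\Ot((R+u_i^2)r_i^2)$. The terms coming from windows are compared using $|\omega(u)-u-R|\le R$. The remaining bound, $|\epsilon_{i+1}\gamma_{i+1}-(y_{i+2}-y_i)^{-1}|\le C(R+u_i^2)r_i^2$, holds in each of three cases. If $i+1$ is jammed, then $Rr_i\ge c$. If it is not jammed and $u_{i+1}\ge u_i$, then $u_{i+1}\asymp y_{i+2}-y_i$. Otherwise $u_ir_i\ge c$. The claim follows, and the terms containing $\eta_i$ contribute
\[
\int(\eta_i(z)+\eta_i(-z))(1+z\beta_i)\,\mu(dz)+\Ot(Rr_i^2q_i^3)=\beta_i\frac{g(u_i)}{v_i}+\Ot(Rr_i^2q_i^3).
\]

\emph{Step 3.} It remains to show that
\begin{equation}\label{Lchi}
\sL\chi=-\sum_i\beta_ig(u_i)/v_i+\Ot(R\cG+R^{-1}\cJ).
\end{equation}
Let $\chi_0$ be $\chi$ with $w_0$ in place of $w$. Then
\[
\chi_0=\ell'\sum_{i<j<l}\frac{\rho_{jl}-\rho_{ij}}{y_l-y_i}=\frac{\ell'}{2\Delta(y)}\sum_jj\,\partial_j^2\Delta(y).
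\]
Derivatives of $\Delta$ are harmonic, so $\sL^y\chi_0=0$. Let $\chi_1$ be the first sum in $\chi$. For $1\le n\le3$, facts (F1) and (F2) give
\begin{equation}\label{dchi}
|\beta_i|\lesssim r_i,\qquad |\partial_j^n\beta_i|\lesssim K_{ij}r_j^{1+n},\qquad |\partial_j^n\chi_1|\lesssim r_j^{2+n}.
\end{equation}
In the last bound, a derivative in the outer index $l$ of $\beta_{ij}$ is handled by $\sum_{l<i<j}r_i\lesssim(j-l)r_l$. By Lemma~\ref{lem:gen}(i),
\[
(\sL-\sL^y)\chi_1=\Ot(R\cG),\qquad |(\sL-\sL^y)\beta_i|\lesssim R\sum_jK_{ij}r_j^2q_j^2,\qquad |\sL^y\beta_i|\lesssim\sum_jK_{ij}r_j^2q_j .
\]
We compare $\sL(\beta_iw)=\beta_i\sL w+w\sL\beta_i+\sum_j\int\nu_j\,\delta_j\beta_i\,\delta_jw\,d\mu$ term by term with the corresponding formula for $\sL^y(\beta_iw_0)$. For the first term we use Lemma~\ref{lem:gen}(iii). For the second we use $|w|\le Cq_i$, $|w-w_0|\le CRq_i^2$ and (F2). For the third we use the second estimate in \eqref{dw}. This gives \eqref{Lchi}.
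\end{proof}

\subsection{A Lyapunov function}

We need a function whose drift dominates the errors in Lemma~\ref{lem:approx}. Let $f(s)=s\psi(s)$ and $\varphi(s)=\int_s^\infty f$, so that $0<\varphi''\le4\psi$. For $m\ge1$ and $i\in\mathbb Z$ put $s_i^m=(y_{i+m}-y_i)/m$, with $s_i^m=\infty$ unless $1\le i\le d-m$. Let
\[
\Phi_m=\sum_i\varphi(s_i^m),\qquad \cF_m=\sum_i\psi(s_i^m),\qquad\text{so that }\cF_2=\cF .
\]
With $G_i^l=1/(ls_i^l)$ we have $b_i^y=\sum_{l\ge1}(G_{i-l}^l-G_i^l)$. Summation by parts gives
\begin{equation}\label{Dm}
D_m:=-\sum_ib_i^y\partial_i\Phi_m=\frac1m\sum_{l\ge1}\sum_{i\in\mathbb Z}\big(f(s_i^m)-f(s_{i+l}^m)\big)\big(G_i^l-G_{i+m}^l\big).
\end{equation}
Every term is non-negative, because $m(s_{i+l}^m-s_i^m)=l(s_{i+m}^l-s_i^l)$. This is the structure behind the monotonicity of gaps of Dyson Brownian motion used in~\cite{DFW}.

\begin{lemma}\label{lem:scales}
There are absolute constants $m_0,c,C$ such that
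\[
\frac{m'^2}m\Big(0.9D_m-\frac4{m^2}\cF_m\Big)\ge c\cF_m-C\cF_{m'}
\]
if $2\le m<m_0$ and $m'=m+1$, and also if $m\ge m_0$ and $m<m'\le m^{4/3}$.
\end{lemma}

\begin{proof}
Write $s_i=s_i^m$ and consider only those $i$ with $s_i<\infty$. Note that $f(ts)\le f(s)/t$ and $\psi(s)\le t^5\psi(ts)$ for $t\ge1$.

First let $m'=m+1$. Call $i$ isolated if $s_{i+l}\ge101s_i$ for $0<|l|\le m$. In that case the terms of \eqref{Dm} for the pairs $\{i,i\pm l\}$, $1\le l\le m$, sum to at least
\[
0.99^2\,\frac{f(s_i)}m\sum_{l=1}^m\Big(\frac1{y_{i+l}-y_i}+\frac1{y_{i+m}-y_{i+m-l}}\Big)\ge0.99^2\,\frac{(4m-2)\psi(s_i)}{m^2}\ge\frac{5\psi(s_i)}{0.9\,m^2}.
\]
No pair is used twice. If $i$ is not isolated, then $\min(s_{i-1}^{m+1},s_i^{m+1})\le102s_i$, so these $i$ contribute at most $C\cF_{m+1}$ to $\cF_m$. This proves the first case, for any fixed $m_0$.

In the second case, call $i$ good if $s_j\ge8s_i$ for some $j\in(i,i+m']$. If $i$ is not good, then $s_i^{m'}\le16s_i$, so these $i$ contribute at most $C\cF_{m'}$ to $\cF_m$. If $i$ is good, take the first such $j$. Then $y_{j+m-1}-y_i\le Cm's_i$. Split $[j,j+m]$ at $j+\lfloor m/2\rfloor$. One of the two halves spans a distance at least $4ms_i$, so it is not contained in $[i,i+m]$. At least $m/2$ intervals $[i+l,i+l+m]$ contain this half. Each of them has $i<i+l\le j+m-1$ and $s_{i+l}\ge4s_i$. For these $l$,
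\[
f(s_i)-f(s_{i+l})\ge\tfrac12f(s_i),\qquad G_i^l-G_{i+m}^l\ge\frac{c\,ms_i}{(m's_i)^2}.
\]
Hence $D_m\ge c\,m\,m'^{-2}(\cF_m-C\cF_{m'})$. Finally, $4m'^2/m^3\le4m_0^{-1/3}$ is small if $m_0$ is large.
\end{proof}

Let $m_1=2$. Put $m_{n+1}=m_n+1$ if $m_n<m_0$, and $m_{n+1}=\lfloor\min(m_n^{4/3},m_nR^{0.005})\rfloor$ otherwise. There are $O(\log\log d)$ values of $n$ with $m_n<d$. For these put $\pi_n=C_1^nm_{n+1}^2/m_n$, where $C_1$ is a large constant. Then $m_{n+1}\le\pi_n\lesssim R^{0.01}m_n$. Since $\cF_m=0$ for $m\ge d$, Lemma~\ref{lem:scales} gives
\begin{equation}\label{telescope}
\sum_n\pi_n\big(0.9D_{m_n}-4m_n^{-2}\cF_{m_n}\big)\ge\cF .
\end{equation}
Define
\[
\Psi=\Psi_0+\Psi_1,\qquad \Psi_0=R^{-0.03}\sum_n\pi_n\Phi_{m_n},\qquad \Psi_1=R^{1.9}\sum_ir_i^2v_i^{-\alpha}.
\]
Since $\varphi(s)\le M^ps^{-p}$,
\begin{equation}\label{Psisize}
0\le\Psi\le R^Cd\sum_ir_i^2q_i^\alpha .
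\end{equation}
For $1\le n\le3$ we also have
\begin{equation}\label{dPsi}
|\partial_j^n\Psi_0|\lesssim R^{-0.02}r_j^n\min(1,Mr_j)^p,\qquad |\partial_j^n(r_i^2)|\le CK_{ij}r_j^{2+n}.
\end{equation}

\begin{lemma}\label{lem:lyap}
We have $\sL\Psi\le-\frac12R^{-0.03}\cF-cR^{1.9}\cG+R^{-0.05}\cJ$.
\end{lemma}

\begin{proof}
Identity \eqref{Dm} holds for $b^h$ if $G_i^l$ is replaced by $1/(l\omega_{i,i+l})$. The derivatives of $-1/\omega(u)$ and of $-1/(u+\ell)$ are at least $0.9(u+R)^{-2}$. Comparing term by term, we get $-\sum_ib_i^h\partial_i\Phi_m\ge0.9D_m$. Also $\frac12\sum_i\partial_i^2\Phi_m\le4m^{-2}\cF_m$. By Lemma~\ref{lem:gen}(i), \eqref{telescope} and \eqref{dPsi},
\begin{align*}
\sL\Psi_0&\le-R^{-0.03}\cF+\Ot\Big(\sum_i\big[r_i^2q_i(Mr_i)^2+r_iq_i^3(Mr_i)+r_iJ_i\big]\Big)\\
&\le-R^{-0.03}\cF+\Ot(R^{1.6}\cG+R^{-1}\cJ).
\end{align*}
For $\Psi_1$ we use the product rule. The terms $v_i^{-\alpha}\sL(r_i^2)$ and the cross terms are $\Ot(q_i^\alpha\sum_jK_{ij}r_j^3q_j)$, so they sum to $\Ot(R^{-1/4}\cG)$. Together with Lemma~\ref{lem:gen}(ii) this gives
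\[
\sL\Psi_1\le-cR^{1.9}\sum_ir_i^2v_i^{-p}+\Ot(R^{1.65}\cG+R^{-0.1}\cJ).
\]
By (F4), $\sum_ir_i^{2+p}\lesssim R^{-p}\cF$. Hence $\cG\le C\sum_ir_i^2v_i^{-p}+\Ot(R^{-3p/4}\cF)$. As $1.9-3p/4<-0.2$, the lemma follows.
\end{proof}

\begin{proposition}\label{prop:super}
Let $\Xi=\chi+\Psi$ and $h^+=he^{\Xi}$. Then
\begin{equation}\label{superineq}
\cH h^+\le\cH h+\frac12\sum_j\int\nu_j(e^{2\delta_j\Xi}-1)\,d\mu\le-\cG ,
\end{equation}
and $V\le h^+$ on $W^d$.
\end{proposition}

\begin{proof}
The first inequality follows from \eqref{tilt}. By \eqref{dchi} and \eqref{dPsi}, for jumps within $W^d$ we have $|\delta_j\Xi|\le o(1)(1+|z|)$ and
\[
|\delta_j\chi|\lesssim r_jq_j^2+r_j^2\sum_iK_{ij}q_i,\qquad |\delta_j\Psi_1|\lesssim R^{1.9}\Big(r_j^2q_j^{1+\alpha}+r_j^3\sum_iK_{ij}q_i^\alpha\Big).
\]
We square these bounds and the one for $\Psi_0$ in \eqref{dPsi}, and use (F2), (F4) and $r_j\lesssim1/R$. This gives
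\[
\frac12\sum_j\int\nu_j(e^{2\delta_j\Xi}-1)\,d\mu\le\sL\chi+\sL\Psi+\Ot(R^{-0.04}\cF+R^{1.8}\cG).
\]
Lemmas~\ref{lem:approx} and~\ref{lem:lyap} now give \eqref{superineq}. Hence $\E_x[h^+(S(t));\tau>t]$ is non-increasing in $t$. For fixed $d$, each factor of $h$ differs from the corresponding factor of $\Delta$ by a bounded amount, and $|\chi|+\Psi\le C_d(1+\min_iu_i)^{-\alpha}$. So Lemma~\ref{lem:fixed} applies to $h^+$, and the limit of this expectation is $V(x)$.
\end{proof}

\section{Lower bound on the harmonic function}\label{sec:lower}

In a jammed configuration most jumps are killed, so we cannot just reverse the sign of $\Psi$ and expand. Instead we find a single jump that compensates for all the others. We select it by an extremal choice of two indices, as in the modulus of continuity method of~\cite{KNV}.

\begin{proposition}\label{prop:sub}
Let $h^-=h\exp(\chi-R^{C_*}\Psi)$, where $C_*\ge2$ is a large constant that does not depend on $\kappa$. Then $\cH h^-\ge0$ and $V\ge h^-$ on $W^d$.
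\end{proposition}

\begin{proof}
As before, the second claim follows from the first and Lemma~\ref{lem:fixed}. If $\cJ=0$, then \eqref{tilt} and Lemmas~\ref{lem:approx} and~\ref{lem:lyap} give
\[
\cH h^-\ge\cH h+\sL\chi-R^{C_*}\sL\Psi\ge0 .
\]

Suppose that $\cJ>0$ and put $\veps=1/\log d$. Choose a window $[i,j]$ that minimises $(y_j-y_i)/(j-i)^{1+\veps}$. Let $\varsigma$ be the minimum and $m=j-i$. Since some index is jammed, $\varsigma\le2R$. Hence $R\le s_i^m=\varsigma m^\veps\le2eR$. By minimality, for $l\ge1$,
\begin{equation}\label{outer}
ls_j^l\ge\varsigma\big((m+l)^{1+\veps}-m^{1+\veps}\big)\ge(1+\veps)ls_i^m ,
\end{equation}
and the same holds for $s_{i-l}^l$. Taking $l=1$ shows that each of the gaps $u_j$ and $u_{i-1}$, if present, is at least $\veps R$. Next,
\[
(\partial_i-\partial_j)\Phi_l=\frac1l\big(f(s_i^l)-f(s_j^l)\big)+\frac1l\big(f(s_{j-l}^l)-f(s_{i-l}^l)\big).
\]
Both terms are non-negative, because $s_i^m\le s_{i\pm l}^m$.

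Now let $l=m_n$ be the largest of our scales with $l\le m$ and $l\ne m-1$. Then $\pi_n\ge m_{n+1}\ge m-1$. Minimality gives $ls_i^l\le\varsigma(m^{1+\veps}-(m-l)^{1+\veps})$. With \eqref{outer} this yields $s_i^l\le CR$ and $s_j^l-s_i^l\ge c\veps lR/m$. Since $-f'\ge cR^{-2}$ on $[R,CR]$,
\[
(\partial_i-\partial_j)\Psi_0\ge R^{-0.03}\,\frac{\pi_n}l\,\frac{c\veps l}{mR}\ge c\veps R^{-1.03}.
\]
By symmetry we may assume that $\partial_j\Psi_0\le-c\veps R^{-1.03}$.

Let $z$ lie in a fixed compact subset of $(0,\infty)$ of positive $\mu$-measure. As $u_j\ge\veps R$, walker $j$ can jump by $z$, and $\nu_je^{\delta_j\chi}\ge c$. By \eqref{dPsi}, $\delta_j\Psi_0=z\partial_j\Psi_0+\Ot(R^{-2})$. The jump decreases $v_{j-1}^{-\alpha}$ and increases $v_j^{-\alpha}$ by $\Ot(R^{-1-\alpha})$, so $\delta_j\Psi_1\le\Ot(R^{-1.1})$. Thus $\delta_j\Psi\le-R^{-1.05}$, and
\[
\cH h^-\ge-d+c\exp(R^{C_*-1.05})>0.\qedhere
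\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:V}]
The nearest-neighbour factors contribute at most $C\sum_ie^{-cu_i}$ to $|\log(h/\Delta(\xi))|$. A dense window contributes at most $C\log d\le R^C\rho_{ij}^2$, and the other windows contribute nothing. Moreover $|\chi|\lesssim d\sum_ir_iq_i$ and $\sum_iq_i^2\le R^C\sum_i(1+u_i)^{-2}$. With \eqref{Psisize}, the bounds $h^-\le V\le h^+$ give $|\log(V/\Delta(\xi))|\le R^C\Omega$. It remains to take $\kappa$ small.
\end{proof}

\section{Convergence to the Airy line ensemble}\label{sec:conv}

\subsection{A brief description of the strategy}

Let $a<3/7$ and $\sigma=T^{1/2}d^{-1/6}$. Fix $\delta\in(0,1/10)$ such that $\sigma\ge d^{1+\delta}$, that is, $T\ge d^{7/3+2\delta}$. Put $t'=Td^{-\delta}$. We take $\kappa$ so small that each factor $R^C$ below is at most $d^{\delta/10}$. Note that $T^\kappa\le R^C$.

We first show that after time $t'$ the ordered random walk is close in total variation to the explicit process with generator $\sL$. We also show that before $t'$ no walker moves far away from the others. Then we insert the walk into the solution of the backward equation for Hermitian Brownian motion. Before $t'$ this solution is insensitive to any single walker, and the entropy bound controls the unknown part of the drift. After $t'$ we compute with $\sL$.

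\subsection{Preliminary lemmas}

The entropy production of the ordered random walk relative to $\sL$ is
\[
\cE=\sum_i\int\big(\nu_i^V\log(\nu_i^V/\nu_i)-\nu_i^V+\nu_i\big)\,d\mu .
\]
For any functions $G_i(z)$ we have the standard inequality
\begin{equation}\label{entineq}
\sum_i\int\nu_i^VG_i\,d\mu\le\cE+\sum_i\int\nu_i(e^{G_i}-1)\,d\mu .
\end{equation}
Let $\sL^V$ be the generator of the ordered random walk. Let $\Gamma_i(t)$ be the sum of $1+|z|$ over the jumps $z$ of $S_i$ up to time $t$. Time integrals below are taken along the path of $S$.

\begin{lemma}\label{lem:entropy}
For all $x\in W^d$ and $t\le2T$,
\begin{enumerate}[(i)]
\item $\E_x^{(V)}\int_t^\infty(\cG+\cE)\le R^Cd^2\min(1,d/t)^{3/2}$;
\item $\E_x^{(V)}\int_0^{2T}\sum_iq_i^2\le R^Cd^2$;
\item $\E_x^{(V)}\sum_i\Gamma_i(t)\le R^Cd(d+t)$.
\end{enumerate}
The same holds for $d-1$ walkers.
\end{lemma}

\begin{proof}
Let $\Theta=\log(h^+/V)$. By Propositions~\ref{prop:super} and~\ref{prop:sub}, $0\le\Theta\le R^C\Psi$. Since $V$ is harmonic, $\sL^V\log(h/V)=\cH h-\cE$. By \eqref{entineq} with $G_i=2\delta_i\Xi$ and by \eqref{superineq}, $\sL^V\Theta\le-\cG-\cE/2$. Put $Y(t)=\E_x^{(V)}\int_t^\infty(\cG+\cE/2)$. Then $Y(t)\le\E_x^{(V)}\Theta(S(t))$, and in particular $Y(0)\le R^Cd^2$.

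For any $\veps>0$ we have $r_i^2q_i^\alpha\le\veps^{-2}r_i^2q_i^p+\veps^p$. We insert this in \eqref{Psisize} and average over the time interval $[t,2t]$ to obtain
\[
Y(2t)\le\frac{R^Cd}{\veps^2t}\,Y(t)+R^Cd^2\veps^p .
\]
Choose $\veps$ so that the coefficient of $Y(t)$ is $1/4$, and iterate from $t=d$. This gives $Y(t)\le R^Cd^2\min(1,d/t)^{p/2}$, which implies (i).

We have $\sum_ir_i^2\le d\veps^2+C\veps^{-3}\cG$. Taking $\veps^2=\min(1,d/t)$ and using (i) on dyadic intervals gives $\E_x^{(V)}\int_0^{2T}\sum_ir_i^2\le R^Cd^2$. Let $\Psi'=\sum_iv_i^{-\kappa}$, so that $\Psi'\le Cd$. By Lemma~\ref{lem:gen}(ii) and by \eqref{entineq} with $G_i=R^{-1}\delta_i\Psi'$,
\[
\sL^V\Psi'\le-c\sum_iv_i^{-2-\kappa}+R^C\Big(\cE+\cG+\sum_ir_i^2\Big).
\]
Here we used $r_iq_i^{1+\kappa}\le R^{-1/4}q_i^{2+\kappa}$ and $\cJ\le R^C\cG$. Hence $\E_x^{(V)}\int_0^{2T}\sum_iv_i^{-2-\kappa}\le R^Cd^2$. Since $v^{-2}\le T^{\kappa/2}v^{-2-\kappa}+T^{-1}$, this proves (ii). Part (iii) follows from (i) and from \eqref{entineq} with $G_i=c(1+|z|)$.
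\end{proof}

The total entropy is of order $d^2$, so it does not prevent the top walker from moving a distance $d^2$ at early times. We rule this out by comparing $V_d$ with $V_{d-1}$. Write $x_{[d]}=(x_1,\dots,x_{d-1})$. The next lemma is proved in the Appendix.

\begin{lemma}\label{lem:harnack}
If $x,x'\in W^d$ and $x_i'\le x_i$ for all $i$, then $V(x)\ge d^{-C(d+\sum_i(x_i-x_i'))}V(x')$.
\end{lemma}

\begin{lemma}\label{lem:insert}
If $\max_i|x_i|\le\sigma$, then $V_d(x)\ge\exp(-R^C(d^{3/2}+\sigma))V_{d-1}(x_{[d]})$.
\end{lemma}

\begin{proof}
We insert an extra walker next to a walker that does not move much. Fix $j\le d-2$ and a large constant $B$, which is a multiple of $\lambda$ in the lattice case. For $x'\in W^{d-1}$ let $I(x')=[x_j'+B,x_j'+2B]$ and
\[
\underline V(x')=\inf_{t\in I(x')}V_d(x_1',\dots,x_j',t,x_{j+1}'+3B,\dots,x_{d-1}'+3B).
\]
Put $\underline V=0$ outside $W^{d-1}$. We claim that
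\begin{equation}\label{insert}
\underline V(x')\ge\frac1d\sum_{i=1}^{d-1}\int\underline V(x'+ze_i)\,d^{-C(1+|z|)1\{i=j\}}\mu(dz).
\end{equation}
Consider the jump chain of the $d$ unconditioned walkers, for which $V_d$ is harmonic. Stop it at the first step made by an old walker; say that walker $i$ jumps by $z$. If $i\ne j$, we keep only the case where this is the very first step. If $i=j$ and $z>0$, we require that the preceding steps, which are independent of $z$, take the new walker upwards into $I(x'+ze_j)$. This has probability at least $d^{-C(1+z)}$. If $i=j$ and $z\le0$, we move the new walker into $I(x'+ze_j)$ after the jump, at the same cost. In all cases the $d$ walkers stay ordered if $x'+ze_i\in W^{d-1}$. This proves \eqref{insert}.

Let $\Upsilon=\log(\underline V/V_{d-1})$, and let $\E'$ refer to the ordered random walk with $d-1$ walkers started from $x_{[d]}$. Dividing \eqref{insert} by $V_{d-1}(x')$ and using Jensen's inequality, we obtain
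\[
\Upsilon(x_{[d]})\ge\E'\,\Upsilon(S(t))-t-C\log d\;\E'\,\Gamma_j(t).
\]
Inserting a walker does not decrease any factor of $\Delta(\xi)$, and the new factors are at least one. So Proposition~\ref{prop:V} gives $\Upsilon\ge-R^C(\Omega+d)$. By Lemma~\ref{lem:entropy}(ii) there is $t\in[d^{3/2},2d^{3/2}]$ with $\E'\Omega(S(t))\le R^Cd^{3/2}$. By Lemma~\ref{lem:entropy}(iii) we can then choose $j$ with $\E'\Gamma_j(t)\le R^Cd^{3/2}$. Thus $\Upsilon(x_{[d]})\ge-R^Cd^{3/2}$.

Finally, take any configuration in the infimum defining $\underline V(x_{[d]})$ and translate it by $-3B$. It lies below $x$ coordinatewise, at total distance at most $C(d+\sigma)$. Lemma~\ref{lem:harnack} completes the proof.
\end{proof}

\begin{lemma}\label{lem:outliers}
If $\max_i|x_i|\le\sigma$, then $\pr_x^{(V)}\big(\sup_{t\le t'}\max_i|S_i(t)|\le d^{-\delta/4}\sqrt{dT}\big)\to1$.
\end{lemma}

\begin{proof}
By symmetry it is enough to consider $S_d$. Let $t_0=0$. By Lemma~\ref{lem:entropy}(ii) we can choose $t_n\in[2^nd^{3/2},2^{n+1}d^{3/2})$ with $\E_x^{(V)}\Omega(S(t_n))\le R^Cd^3/t_n$, for $n\geq1$ up to the first $t_n\ge t'$. Put $k_0=d^{3/2}+\sigma$ and $k_n=d+d^3/t_n$. By Markov's inequality and Lemma~\ref{lem:entropy}(iii), with probability tending to one we have $\Omega(S(t_n))\le R^Ck_n$ and $S_d(t_n)-S_1(t_n)\le T^3$ for all these $n$. Proposition~\ref{prop:V} then gives
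\[
\big|\log V_d(S(t_n))-\log V_{d-1}(S_{[d]}(t_n))\big|\le R^Ck_n .
\]
For $n=0$ the lower bound on this difference is Lemma~\ref{lem:insert}.

As in~\cite{DFW}, we now drop the constraint on one walker. Let $E$ be an event determined by the increments of $S_d$ on $[t_n,t_{n+1}]$. We apply the Markov property at $t_n$, bound $V_d$ by $V_{d-1}$ at $t_{n+1}$, and use the harmonicity of $V_{d-1}$. This shows that the $\pr_x^{(V)}$-probability of $E$, intersected with the bounds above, is at most $e^{R^Ck_n}\pr(E)$.

An unconditioned walk moves a distance $Z$ during $[t_n,t_{n+1}]$ with probability at most $2\exp(-c\min(Z,Z^2/t_{n+1}))$. We take $Z=R^C(k_n+\sqrt{k_nt_{n+1}})$ with $C$ large, and sum over $n$. With probability tending to one,
\[
\sup_{t\le t'}|S_d(t)|\le R^C\big(\sqrt{dt'}+d^{3/2}+\sigma\big)\le d^{-\delta/4}\sqrt{dT}.\qedhere
\]
\end{proof}

\subsection{Comparison with Hermitian Brownian motion}

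Let $H(t)$ be a $d\times d$ Hermitian Brownian motion with $\E|H_{ij}(t)|^2=t$. Its eigenvalues are non-intersecting Brownian motions started from zero. Put $s=R/\sigma$, $t_*=T-2L\sigma^2$ and $t^*=T+2L\sigma^2$, and take any times $t_*\le t_1<\dots<t_N\le t^*$. We call a smooth function $F$ of $N$ Hermitian matrices \emph{admissible} if it depends only on their spectra, $|F|\le1$, and
\begin{equation}\label{adm}
|D^nF[B^{(1)},\dots,B^{(n)}]|\le Cs^n\prod_{i=1}^n\|B^{(i)}\|,\qquad1\le n\le4 .
\end{equation}
Here the norm of an $N$-tuple of matrices is the largest of their operator norms. We identify a vector with the corresponding diagonal matrix, and write $\xi(t)=(S_i(t)+\ell i)_{i\le d}$.

\begin{proposition}\label{prop:compare}
Uniformly in $\max_i|x_i|\le\sigma$, in the times $t_j$, and in admissible $F$,
\[
\E_x^{(V)}F\big((\xi(t_j))_{j\le N}\big)-\E F\big((\xi(0)+H(t_j))_{j\le N}\big)\to0 .
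\]
\end{proposition}

Let $U(t,A)$ be the expectation of $F$ for a Hermitian Brownian motion that is at $A$ at time $t$. The matrices observed at the times $t_j<t$ enter as parameters. The function $U$ is unitarily invariant, and it satisfies \eqref{adm} jointly in $A$ and the parameters. Let $E_{ij}$ be the matrix units. Harish-Chandra's formula for radial parts~\cite{HC} states that, for an invariant function $U$ and at a diagonal matrix $\xi$ with distinct entries,
\[
\sum_{i_1,\dots,i_n}D^nU[E_{i_1i_2},E_{i_2i_3},\dots,E_{i_ni_1}]=\frac1{\Delta(\xi)}\sum_i\partial_i^n(\Delta U)(\xi).
\]
For $n=2$ this gives $(\partial_t+\sL^\xi)U=0$ between the times $t_j$, where $\sL^\xi=\sum_i(\frac12\partial_i^2+b_i\partial_i)$ and $b_i=\partial_i\Delta(\xi)/\Delta(\xi)$. We denote the expression for $n=3$ by
\[
\cD U=\sum_i\big(\partial_i^3U+3b_i\partial_i^2U+6c_i\partial_iU\big),\qquad c_i=\frac{\partial_i^2\Delta(\xi)}{2\Delta(\xi)} .
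\]
Put $U_{ij}=D^2U[E_{ij},E_{ji}]$. Then $U_{ii}=\partial_i^2U$, and second order perturbation theory gives $U_{ij}=(\partial_iU-\partial_jU)/(\xi_i-\xi_j)$ for $i\ne j$.

\begin{lemma}\label{lem:U}
\begin{enumerate}[(i)]
\item $\sum_i|\partial_iU|\le Cs$, and $\sum_i|U_{i,i+m}|\le Cs^2$ for every $m\ge0$.
\item $|\cD U|\le Csd/(t_*-t)$ for $t<t_*$.
\item $|\cD U|\le R^C(ds^3+s^2\max_iq_i+s^{4/3}\cG^{1/3})$ for all $t$.
\item There is $c_1>0$ such that $\max_i|\partial_iU|\le Cs/d$ if $t\le t'$ and $\max_i|\xi_i|\le c_1\sqrt{dT}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) For the first bound, apply $DU$ to a diagonal matrix of signs. For the second, let $\veps_i$ be the sign of $U_{i,i+m}$ and let $\veps'_i$ be independent random signs. Then
\[
\sum_i|U_{i,i+m}|=\E\,D^2U\Big[\sum_i\veps_i\veps_i'E_{i,i+m},\ \sum_i\veps_i'E_{i+m,i}\Big],
\]
and both matrices have norm at most one.

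(ii) Put $\theta=t_*-t$ and $\tilde U=U(t_*,\cdot)$, so that $U(t,A)=\E\,\tilde U(A+H(\theta))$. Two Gaussian integrations by parts give
\[
\cD U=\theta^{-2}\,\E\,D\tilde U(\xi+H(\theta))\big[H(\theta)^2-d\theta I\big].
\]
It remains to use $\E\|H(\theta)\|^2\le Cd\theta$.

(iii) Since $|b_i|\le R^Cq_i$, the first two terms of $\cD U$ are bounded using \eqref{adm} and (i). For the third, write
\[
\sum_ic_i\partial_iU=\sum_{i<j<l}\frac{U_{jl}-U_{ij}}{\xi_l-\xi_i}.
\]
Let $G_m$ be the maximum of $(j-i)/(\xi_j-\xi_i)$ over all windows with $j-i\ge m$. The sum is $\Ot(\sum_mG_m\sum_i|U_{i,i+m}|)$. By (F1), $G_m\le R^C\max_iq_i$ and $mG_m^5\le R^C\cG$. The term $m=1$ is therefore at most $R^Cs^2\max_iq_i$. For $m\ge2$, part (i) gives
\[
G_m\sum_i|U_{i,i+m}|\le CG_m\min(s^2,sG_m/m)\le Cs^{4/3}G_m^{5/3}m^{-2/3}\le R^Cs^{4/3}\cG^{1/3}/m .
\]

(iv) With the notation of (ii), write $\xi+H(\theta)=O\Lambda O^*$, where $\Lambda$ is diagonal and $O\in SU(d)$. Then $\partial_iU=\E\sum_n\partial_n\tilde U(\Lambda)|O_{in}|^2$, and $\sum_n|\partial_n\tilde U|\le Cs$. Outside an event of probability $e^{-d}$ we have $\|\Lambda\|\le C\sqrt{dT}$. Given $\Lambda$, the matrix $O$ has density proportional to $\exp(\theta^{-1}\Tr(\xi O\Lambda O^*))$ with respect to Haar measure. In the Hilbert--Schmidt metric, the Hessian of the exponent has norm at most $4\|\xi\|\|\Lambda\|/\theta$. This is at most $d/4$ if $c_1$ is small, because $\theta\ge T/2$. The Ricci curvature of $SU(d)$ equals $d/2$ \cite[Appendix~F]{AGZ}. By the Bakry--\'Emery criterion~\cite{BGL}, every real $1$-Lipschitz function of $O$ has conditional variance at most $4/d$. Multiplying $O$ on the right by a diagonal matrix in $SU(d)$ preserves its law, so $O_{in}$ has conditional mean zero. Hence $\E[|O_{in}|^2\mid\Lambda]\le8/d$.
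\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
The process $U(t)=U(t,\xi(t))$, with the observed values of $\xi$ as parameters, is almost surely continuous at the times $t_j$. We must show that $\E_x^{(V)}[U(t^*)-U(0)]\to0$.

\emph{Step 1: the generator.} Let $\mathsf e=R^C(s^2\sum_iq_i^2+ds^4)$, where $C$ may change from line to line. By \eqref{factor},
\[
\int z^2\nu_i\,d\mu=1+b_i\E X^3+O(R^Cq_i^2),\qquad \int z^3\nu_i\,d\mu=\E X^3+O(R^Cq_i),
\]
and $\tilde m_i:=\int z\nu_i\,d\mu-b_i-c_i\E X^3=O(R^Cq_i^2)$. More precisely,
\begin{equation}\label{mtilde}
\tilde m_i=\int z\big(\eta_{i-1}(z)+\eta_i(-z)\big)\mu(dz)+O\big(R^C(r_i^2q_i+r_iq_i^3)\big).
\end{equation}
Indeed, if $i$ lies in a dense window, then $Mr_i\ge c$ and these bounds are trivial. Otherwise $i$ is not jammed, and $N_i^0B_i$ agrees with $\Delta(\xi+ze_i)/\Delta(\xi)$ up to order $z^2$. Its higher coefficients are $\Ot(r_i^2q_i)$ by (F3). Also by (F3), each $\eta$ multiplied by a non-constant term of the other factors is $\Ot(r_iq_i^3)$.

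A Taylor expansion with a fourth order remainder, together with $s^3q_i\le s^2q_i^2+s^4$, now gives
\begin{equation}\label{LU}
(\partial_t+\sL)U=\frac{\E X^3}6\,\cD U+\sum_i\tilde m_i\partial_iU+O(\mathsf e).
\end{equation}
In the same way,
\begin{equation}\label{crude}
(\sL-\sL^\xi)G=O(\mathsf e)\qquad\text{if the $n$-th derivatives of $G$ are $O(s^{n+1})$ for $1\le n\le3$.}
\end{equation}
Note that $sd\le Rd^{-\delta}$ and $Tds^4=R^4d^{5/3}/T$. So $\int\mathsf e$ is negligible whenever $\int\sum_iq_i^2\le R^Cd^2$.

\emph{Step 2: times before $t'$.} Let $\varrho=c_1\sqrt{dT}/3$ and stop the process when $\max_i|\xi_i|$ exceeds $\varrho$. By Lemma~\ref{lem:outliers} this happens before $t'$ with probability $o(1)$. A jump with $|z|>2\varrho$ causes stopping. So we may omit such jumps from Dynkin's formula, at a cost $o(1)$. Omitting them changes $\sL U$ by at most $Cde^{-c\varrho}$.

For all other jumps, Lemma~\ref{lem:U}(iv) gives $|\delta_iU|\le C|z|s/d$. By \eqref{entineq}, applied to $\pm\veps(d/s)\delta_iU$ with $\veps=c\min(1,d/t)$,
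\[
|(\sL^V-\sL)U|\le\frac{Cs}d\Big(\frac\cE\veps+\veps d\Big).
\]
By Lemma~\ref{lem:entropy}(i), used on dyadic intervals, the expected time integral of this is at most $R^Csd$. In \eqref{LU}, the first term has integral at most $R^Csd$ by Lemma~\ref{lem:U}(ii). The second is at most $R^C(s/d)\sum_iq_i^2$, so its expected integral obeys the same bound by Lemma~\ref{lem:entropy}(ii). Hence $\E_x^{(V)}[U(t')-U(0)]\to0$.

\emph{Step 3: times after $t'$.} Let $\mathbf Q$ be the law of the process that follows $\pr_x^{(V)}$ up to $t'$ and then has generator $\sL$. The relative entropy of $\pr_x^{(V)}$ with respect to $\mathbf Q$ on $[0,t^*]$ is $\E_x^{(V)}\int_{t'}^{t^*}\cE\le R^Cd^{-3\delta/2}$. By Pinsker's inequality we may work under $\mathbf Q$. By Lemma~\ref{lem:entropy} and Markov's inequality, with probability tending to one under either law,
\begin{equation}\label{good}
\int_{t'}^{t^*}\sum_iq_i^2\le R^Cd^2,\qquad\int_{t'}^{t^*}\cG\le d^{-\delta}.
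\end{equation}
We stop the process when either integral, taken up to the current time, reaches its bound.

The main term of \eqref{mtilde} has to be removed by a corrector. Let $\mathbf w(t)$ be the vector $(w(u_1),\dots,w(u_{d-1}),0)$ at time $t$. Replace $\xi$ by $\xi+\veps\mathbf w$ both at time $t$ and at all past observation times, and let $Z(t)$ be the derivative of $U(t)$ at $\veps=0$. Then $|Z|\le Cs$, and $Z$ is continuous at the times $t_j$. We have $Z=\sum_iw(u_i)\partial_iU+Z'$, where $Z'$ comes from the parameters and solves $(\partial_t+\sL^\xi)Z'=0$. Differentiating the backward equation gives
\[
(\partial_t+\sL^\xi)\partial_iU=\sum_{j\ne i}\frac{U_{ij}}{\xi_i-\xi_j}=O(R^Cs^2q_i).
\]
We apply \eqref{crude} to $Z'$, and to $\sum_iw(u_i)\partial_iU$ with frozen coefficients. The cross terms in the product rule are $O(s^2\sum_iv_i^{-2})$. Therefore
\[
(\partial_t+\sL)Z=\sum_i\partial_iU\,\sL w(u_i)+O(\mathsf e).
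\]
Since $|\partial_{i+1}U-\partial_iU|\le Cs^2(u_i+\ell)$, the main term of \eqref{mtilde} contributes $\sum_i\partial_iU\,g(u_i)/v_i+O(\mathsf e)$ to \eqref{LU}. It cancels against the main term in Lemma~\ref{lem:gen}(iii), and we obtain
\[
|(\partial_t+\sL)(U+Z)|\le C|\cD U|+R^Cs\Big(\max_ir_i^2q_i+\sum_ir_iq_i^3\Big)+\mathsf e .
\]

We integrate this under \eqref{good}. Since $\max_ir_i^2q_i\le T^{-3/5}+CT^{2/5}\cG$, this term contributes at most $R^CsT^{2/5}\le R^Cd^{-1/15}$. By the Cauchy--Schwarz inequality,
\[
\int\sum_ir_iq_i^3\le C\Big(\int\sum_iq_i^2\Big)^{1/2}\Big(\int\cG\Big)^{1/2}\le R^Cd .
\]
For $t\le t_*-\sigma^2$, Lemma~\ref{lem:U}(ii) bounds the integral of $|\cD U|$ by $R^Csd$. The remaining time interval has length $C\sigma^2$. There Lemma~\ref{lem:U}(iii) and H\"older's inequality give the bound
\[
R^C\big(ds^3\sigma^2+s^2\sigma d+(s\sigma)^{4/3}d^{-\delta/3}\big)\le R^Cd^{-\delta/3}.
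\]
All these terms tend to zero, which completes the proof.
\end{proof}

\subsection{Convergence to the Airy line ensemble}

\begin{proof}[Proof of Theorem~\ref{thm:airy}]\label{thm:airy}\renewcommand{\qedsymbol}{}
\end{proof}
\vspace{-3.2em}
\begin{proof}[\phantom{Proof of Theorem 1}]
We prove Theorem~\ref{thm:main}. The entries of $\xi(t)-S(t)$ and of $\xi(0)$ are $o(\sigma)$. By Weyl's inequality, the eigenvalues of $\xi(0)+H(t)$ are within $o(\sigma)$ of those of $H(t)$. So after rescaling they converge to $\mathcal L$.

We build admissible functions from smoothed maxima, as is usual in the Lindeberg method; see for example~\cite{CCK}. For $n\le k$ let $A^{(n)}$ denote the action of $A$ as a derivation on the $n$-th exterior power of $\mathbb C^d$, and put
\[
\Sigma_n(A)=s^{-1}\log\Tr\exp(sA^{(n)}).
\]
This differs from the sum of the $n$ largest eigenvalues of $A$ by at most $ns^{-1}\log d=o(\sigma)$. Duhamel's formula and H\"older's inequality for traces show that the $m$-th derivative of $\Sigma_n$ has norm at most $Cs^{m-1}$. Let $\tilde\Sigma_n(t_j)$ be $\Sigma_n$ evaluated at the $j$-th matrix, minus $n$ times the centring in the definition of $X^T$ at time $t_j$. Any smooth compactly supported function of finitely many of the variables $\tilde\Sigma_n(t_j)/\sigma$ is admissible, up to a constant factor. So Proposition~\ref{prop:compare} gives convergence of the finite-dimensional distributions.

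For tightness, let $(t_j)$ be a grid of mesh $T^{-3}$ covering the time interval in the theorem. The total jump rate is $d$, so with probability tending to one no grid interval contains two jumps. It is therefore enough to control the oscillation on the grid. For $\veps>0$ consider
\[
\frac1{s\sigma}\log\sum_{|t_i-t_j|\le\veps\sigma^2}\exp\big(s(\tilde\Sigma_n(t_i)-\tilde\Sigma_n(t_j))\big).
\]
This is within $C\log T/R=o(1)$ of the modulus of continuity of $\tilde\Sigma_n/\sigma$ on the grid. Any smooth step function of it is admissible. So by Proposition~\ref{prop:compare} this modulus of continuity is asymptotically no larger than the Brownian one. Hence for each $n\le k$ the oscillation of $X_1^T+\dots+X_n^T$ over intervals of length $\veps$ tends to zero in probability, as $T\to\infty$ and then $\veps\to0$. Together with convergence of the finite-dimensional distributions, this gives weak convergence in the uniform metric~\cite{Bill}.
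\end{proof}

\section{Optimality of the exponent}\label{sec:opt}

\begin{proof}[Proof of Theorem~\ref{thm:opt}]
Let $z_j=j-(d+1)/2$ and $Z_j=S_j-x_j+z_j$. Then $\tau$ is the first collision time of the simple random walks $Z_j$, and by Lemma~\ref{lem:fixed} the Doob transform is the one by $\Delta(Z)$. Exchanging two walks after they meet shows that, for symmetric $\phi$,
\[
\E_x^{(V)}\phi(Z(T))=\E[\phi(Z(T))\Delta(Z(T))]/\Delta(z).
\]
We take $\phi(Z)=\sum_je^{\theta Z_j}$ and obtain $\Delta(Z)/\Delta(z)$ as the limit of $\det[e^{w_iZ_j}]/\det[e^{w_iz_j}]$ as $w\to0$. Multiplying the determinant by $\phi$ gives the sum of the determinants in which one $w_i$ is replaced by $w_i+\theta$. Moreover $\det[e^{w_iz_j}]=\prod_{i<j}2\sinh((w_j-w_i)/2)$. So the expectation is
\[
\lim_{w\to0}\sum_ie^{T(\cosh(w_i+\theta)-\cosh w_i)}\prod_{j\ne i}\frac{\sinh((w_i+\theta-w_j)/2)}{\sinh((w_i-w_j)/2)} .
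\]
Writing this as a sum of residues and shifting the variable by $\theta/2$ gives
\[
\E_x^{(V)}\sum_je^{\theta Z_j(T)}=\frac1{2\sinh(\theta/2)}\oint e^{2T\sinh(\theta/2)\sinh\omega}\Big(\frac{\sinh(\omega/2+\theta/4)}{\sinh(\omega/2-\theta/4)}\Big)^d\frac{d\omega}{2\pi i},
\]
where the contour encloses $\theta/2$.

Let $\sigma=T^{1/2}d^{-1/6}$ and $\theta=\vartheta/\sigma$, with $\vartheta>0$ fixed. Put $\epsilon=\sqrt{d/T}$, so that $\epsilon\to0$ and $\theta=\vartheta\epsilon d^{-1/3}$. On the circle $\omega=\epsilon e^{it}$ the logarithm of the integrand is
\[
T\theta\omega+\frac{d\theta}\omega+\frac{d\theta^3}{12\omega^3}+O(d^{-2/3}+d\theta\epsilon).
\]
Its real part is at most $2\vartheta d^{2/3}\cos t+\vartheta^3/12+o(1+d/\sigma)$. We apply Laplace's method, and use $\vartheta d^{2/3}=\theta\sqrt{dT}$ and $S_d=Z_d-d/2+O(1)$. This gives
\begin{equation}\label{laplace}
\E_x^{(V)}\exp\Big(\vartheta\,\frac{S_d(T)-2\sqrt{dT}}\sigma\Big)\le(1+o(1))\frac{e^{\vartheta^3/12}}{2\sqrt\pi\,\vartheta^{3/2}}\exp\Big(-\Big(\frac12-o(1)\Big)\frac{\vartheta d}\sigma\Big).
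\end{equation}
If $a>3/7$, then $d/\sigma\to\infty$, and \eqref{laplace} shows that $X_1^T(0)\to-\infty$ in probability.

If $a=3/7$, then $d/\sigma\to1$. It is known that $\E\sum_ie^{\vartheta\mathcal L_i(0)}=e^{\vartheta^3/12}/(2\sqrt\pi\,\vartheta^{3/2})$; see~\cite{Ok}. If $X_1^T(0)$ converged to $\mathcal L_1(0)$, then \eqref{laplace} and Fatou's lemma would give
\[
\E e^{\vartheta\mathcal L_1(0)}\le e^{-\vartheta/2}\,\E\sum_ie^{\vartheta\mathcal L_i(0)}\qquad\text{for all }\vartheta>0 .
\]
The points $\mathcal L_i(0)$ form a determinantal process with a Hermitian kernel, so $\pr(\mathcal L_1(0)>t)\sim\E\#\{i:\mathcal L_i(0)>t\}$ as $t\to\infty$. Hence the ratio of the two expectations tends to one as $\vartheta\to\infty$. This is a contradiction.
\end{proof}

\appendix
\section{Two lemmas on one-dimensional walks}

\begin{proof}[Proof of Lemma~\ref{lem:two}]
Let $\tilde S$ be the discrete-time walk with increments $\pm X$, where the sign is fair and independent of $X$. Let $\mathsf H>0$ be the size of its first strict descending ladder height, and let $\mathsf U$ be the renewal measure of $\mathsf H$. The variable $\mathsf H$ has an exponential moment, and on $(0,\infty)$ its law dominates half the law of $|X|$. So it has an absolutely continuous component, or its support generates $\lambda\mathbb Z$. We use the key renewal theorem with exponential rate; see \cite[Theorem~VII.2.10]{As}, and \cite[Theorem~15.1.1]{MT} for the lattice case. It states that if $|\phi(u)|\le Ce^{-cu}$, then
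\[
\phi*\mathsf U(u)=\int_{[0,u)}\phi(u-t)\,\mathsf U(dt)
\]
converges exponentially fast as $u\to\infty$, along the lattice if there is one.

Put $v(u)=\E[\mathsf H]\,\mathsf U[0,u)$. This is the classical harmonic function of $\tilde S$ killed on entering $(-\infty,0]$. By Wald's identity, $v(u)-u$ is the mean overshoot, which equals $\phi*\mathsf U(u)$ for $\phi(u)=\E(\mathsf H-u)^+$. Its limit $\ell$ is positive in the non-lattice case. This proves (i).

Choose $z_0$ such that both $\pr(X\ge z_0)$ and $\pr(0<X\le z_0)$ are positive. Then $\pr(\veps\le\mathsf H\le z_0)>0$ for some $\veps>0$. By (i), every interval of a large fixed length in $[0,\infty)$ has $\mathsf U$-measure at least $c$. From a renewal point a bounded distance below $[u-z_0,u)$, a bounded number of steps in $[\veps,z_0]$ leads into this interval. This proves (ii).

By (i), $|g(u)|\le Ce^{-cu}$. Let $W(u)$ be half the expected sum of $g$ along the killed walk started from $u$, and put $w=W/v$. Then $\sL_2w=-g/v$. Decomposing the path at the descending ladder epochs gives $W=\frac12\phi*\mathsf U$ with $\phi(u)=\int g(u+t)\,\mathsf U^+(dt)$, where $\mathsf U^+$ is the renewal measure of the weak ascending ladder heights. Since $|\phi(u)|\le Ce^{-cu}$, the function $W$ converges exponentially fast to some $\ell'$. This proves (iii).

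Finally, $v\,\sL_2v^{-\vartheta}=\sum_\pm\E\,v(u\pm X)^{1-\vartheta}-2v^{1-\vartheta}$. By (i), (ii) and the strict concavity of $t^{1-\vartheta}$, this is at most $-c_\vartheta v^{-1-\vartheta}$. This proves (iv).
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:harnack}]
Let $C_0$ be a large constant and $D\ge C_0$. We claim that a single walker can be moved down into a prescribed interval of length $1/d$ at distance $D$, in $O(D)$ steps and with probability at least $d^{-1}e^{-CD}$, while staying between its initial and final positions. In the lattice case the target is a prescribed lattice point.

To see this, use negative steps of bounded size until the walker is about $C_0/2$ from the target. Then make a bounded number of adjusting steps, followed by a bounded number of negative steps. The adjusting steps can be chosen so that their sum has a density bounded below on any given bounded interval. In the lattice case they can be chosen so that it takes any given lattice value. This follows from condition (ii) of Section~\ref{sec:class}, as $X$ takes both signs.

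Now move the walkers $1,2,\dots,d$ in this order. Walker $i$ is moved into $x_i'-C_0-1+[(i-1)/d,i/d)$, or in the lattice case to $x_i'-C_0$ with $C_0\in\lambda\mathbb Z$. The walkers stay ordered, and the final gaps are at least those of $x'$. In the jump chain, each step of a prescribed walker costs a further factor $1/d$. The lemma follows because $V$ is harmonic and non-decreasing in the gaps.
\end{proof}

\end{document}
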